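\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\eps{\varepsilon}\def\vt{\vartheta}\def\Id{\mathrm{Id}}
\def\div{\operatorname{div}}\def\curl{\operatorname{curl}}\def\tr{\operatorname{tr}}
\def\BS{\mathcal B}\def\LL{\mathcal L}\def\QQ{\mathcal Q}\def\TT{\mathcal T}
\def\la{\lessapprox}\def\ga{\gtrapprox}\def\tO{\widetilde O}
\def\step#1#2{\medskip\noindent\emph{\underline{Step #1.} #2.}}

\begin{document}
\title[Almost Lipschitz solutions to the Euler equations]{Cauchy problem for almost Lipschitz solutions to the incompressible Euler equations}
\author{Claude}
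\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the unforced Euler equations on the $3$-dimensional torus above Onsager's exponent. We prove that every smooth divergence free field can be approximated in $C^\theta$, for any $\theta<1$, by initial data which admit, locally in time, uncountably many solutions. These solutions conserve the kinetic energy and have modulus of continuity $r|\log r|^{1+\nu}$, with $\nu>0$ arbitrary. For $\nu=0$ uniqueness holds.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We are concerned with the Cauchy problem
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\partial_tv+\div(v\otimes v)+\nabla p=0&&\text{in }\T^3\times(0,T)\\
&\div v=0&&\text{in }\T^3\times(0,T)\\
&v(\cdot,0)=v_0&&\text{in }\T^3
\end{aligned}\right.
\end{equation}
on $\T^3=\R^3/(2\pi\Z)^3$. By a solution we mean a continuous pair $(v,p)$ satisfying \eqref{euler} in distributions. We call $v_0$ \emph{wild in $C^\theta$} if, for some $T>0$, it admits infinitely many solutions in $L^\infty(0,T;C^\theta)$ whose kinetic energy does not exceed the initial one.

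Daneri \cite{Dan} proved that, for $\theta<\frac1{16}$ and any positive smooth $e:[0,1]\to\R$, infinitely many data admit infinitely many $C^\theta$ solutions with kinetic energy $e$. Wild data were then shown to be dense in $L^2$, with $T$ arbitrary, by Daneri and Sz\'ekelyhidi \cite{DS} for $\theta<\frac15$ and by Daneri, Runa and Sz\'ekelyhidi \cite{DRS} for $\theta<\frac13$. The last result builds on the proof of Onsager's conjecture \cite{Ise,BDSV}. These schemes prescribe the energy, and so they cannot cross the exponent $\frac13$, above which the energy is conserved \cite{CET}.

Above $\frac13$, non-uniqueness is known for special data. In \cite{Men,CZZ} the data are almost Lipschitz steady states, but the solutions are not shown to keep this regularity. Vishik \cite{Vis} obtained non-unique planar flows with vorticity in $L^p$ by using a force. The force was recently removed by Choi \cite{Choi}, Coiculescu \cite{Coi} and Hou, Qin, Song and Zhang \cite{H1,H2}; see also \cite{Hex}. In particular there are planar data with two solutions lying in every $C^\theta$, $\theta<1$, and \cite{H2} finds the sharp threshold for arrays of neutral vortices. These constructions concern particular configurations and rely on the planar transport of vorticity.

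Here we prove that wild data are dense in three dimensions for the whole range $\theta<1$. No symmetry and no force are involved.

\begin{theorem}\label{main}
There is an absolute constant $c_*>0$ with the following property. Let $V\in C^\infty(\T^3;\R^3)$ be divergence free, let $T>0$ satisfy $T\|V\|_{H^3}\le c_*$, and let $\theta\in(0,1)$, $\eta>0$, $\nu>0$. Then there is a divergence free $v_0$, of class $C^1$ outside one point, with $\|v_0-V\|_{C^\theta}<\eta$, which is the initial datum of a continuum of distinct solutions of \eqref{euler} satisfying, for all $t\in[0,T]$,
\begin{align}
&|v(x,t)-v(x',t)|\le C|x-x'|\,\bigl|\log|x-x'|\bigr|^{1+\nu}\quad\text{if }|x-x'|\le\tfrac12,\label{modulus}\\
&\int_{\T^3}|v(x,t)|^2dx=\int_{\T^3}|v_0(x)|^2dx.\notag
\end{align}
In particular, for every $\theta<1$ the data which are wild in $C^\theta$ are dense among the divergence free fields of $L^2(\T^3)$.
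\end{theorem}

Taking $V=0$, $T=1$ and applying Galilean boosts, we get the theorem of \cite{Dan} for all $\theta<1$ and every constant $e>0$. By \cite{CET} no other $e$ is possible when $\theta>\frac13$. Unlike \cite{DRS}, our density result is local in time. We reach the order of the classical existence time of $V$, and we do not know whether one can reach its whole lifespan.

\begin{remark}
The condition $\nu>0$ is sharp, by a Yudovich-type argument. Let $v,v'$ satisfy \eqref{modulus} with $\nu=0$ and set $w=v-v'$. Then $\frac d{dt}\|w\|_{L^2}^2=-2\langle\nabla v,w\otimes w\rangle$, in the duality of $H^{-1/2}$ and $H^{1/2}$. Splitting off the mollification of $v$ at scale $\ell$ bounds this by $C(|\log\ell|\,\|w\|_{L^2}^2+\ell^{1/4})$. The choice $\ell=\|w\|_{L^2}^8$ and Osgood's lemma give uniqueness.
\end{remark}

The datum $v_0$ contains a sequence of small wave packets. A disturbance of the $(n+1)$-th packet produces a weak strain at the $n$-th, which amplifies it. Thus a disturbance of the $N$-th packet reaches the first one, however large $N$ is. This scheme appears in the planar works \cite{Choi,H1,H2}: a finite chain of unstable units coupled through their quadrupole fields, a seed at the last scale, and a compactness argument. The tuning of a reference solution and the use of relative error estimates appear in \cite{Choi}. For earlier inverse cascades see \cite{CP}.

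In three dimensions there is no a priori bound for a unit after its instability has saturated. The new point of this paper is an amplifier which switches itself off before saturation. Each packet is a localized sinusoidal shear. Such a shear is unstable exactly to transverse waves longer than its own wavelength \cite{MS}. We use a wave which is only slightly longer, and the surrounding strain shortens it to a stable one after a short time. The datum contains this wave in its decaying mode, and a change of the strain transfers part of it to the growing mode. All other unstable wavelengths are excited so weakly that they never matter. We also use three known devices: plane waves on a linear flow \cite{CC}, Arnold's energy--enstrophy form, and the correction of a very accurate approximate solution by a crude energy estimate \cite{Gre}. Localized oscillations on a smooth flow also underlie the blow-up constructions of OpenAI (see \cite{Zhe}) and of \cite{ABC}. We use no result of those papers.

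\subsection{Structure of the paper}
Section \ref{S2} states the properties of a single packet. Section \ref{S3} treats the linear instability, Section \ref{S4} constructs the packets, and Section \ref{S5} proves the statements of Section \ref{S2}. In Section \ref{S6} we insert finitely many packets in a smooth flow, and in Section \ref{S7} we prove Theorem \ref{main}.

\subsection{Notation}
By the scaling $v\mapsto\lambda v(x,\lambda t)$ we may assume $\|V\|_{H^3}\le1$ and $T=c_*$. We write $\BS$ and $\BS_{\rm per}$ for the Biot--Savart operators of $\R^3$ and $\T^3$, and $\BS_0\omega=\BS_{\rm per}\omega-(\BS_{\rm per}\omega)(0)$. The Leray projector of $\R^3$ is $\mathbb P$. We set $S=\operatorname{diag}(\frac14,-\frac14,0)$ and, for $k\in\Z^2$ with $k_2\ne0$,
\[
\Pi_k=|k|^{-4}k^\perp\otimes k^\perp-e_2\otimes e_2,\qquad k^\perp=(k_2,-k_1,0).
\]
We fix $\chi:\R^3\to[0,1]$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$, with $|\nabla^i\chi|\le C^{i+1}(i!)^2$.

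The constants are chosen in this order: $c_0$ and $c_*$ small and absolute, $K$ large and absolute, $\beta\le\min\{\nu/3,1/30\}$ small, the background flow of Lemma \ref{background}, and finally $n_0$ large. For $n\ge n_0$ let
\begin{gather*}
L_n=n!,\qquad\eps_n=e^{-L_n},\qquad\tau_n=L_n^{-\beta},\qquad M_n=KL_{n+1}\tau_n^{-2}\le L_n^{1+3\beta},\\
r_n=4^{-n},\qquad x_n=r_ne_3,\qquad B_n=\overline B(x_n,r_n/10),\qquad B_n^*=\overline B(x_n,r_n/2).
\end{gather*}
The balls $B_n^*$ are disjoint. For vector fields on $B_n^*$ we put
\[
|h|_n=r_n^{-1}\sup|h|,\qquad\|\psi\|_{(n)}=\max_{0\le i\le6}r_n^{i-2}\sup|\nabla^i\psi|.
\]
When dealing with the $n$-th packet, $A\la B$ means $A\le\eps_n^{-o(1)}B$, where $o(1)\to0$ as $n\to\infty$, and $\tO(B)$ is a quantity of norm $\la B$. Powers of $L_n$ and of $r_n^{-1}$ are $\la1$. The constants $C$ and the terms $o(1)$ never depend on the number of packets.

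\section{Main amplification step}\label{S2}

In Sections \ref{S2}--\ref{S5} we fix $n\ge n_0$ and usually omit it.

\begin{definition}
An \emph{ambient field} is a continuous $h:B_n^*\times[0,T]\to\R^3$ with $\div h=0$, $\curl h=0$ and $|h(t)-Sx|_n\le c_0$. A \emph{packet} in $h$ is a divergence free solution $\omega$, smooth in $x$ and supported in $B_n$, of
\begin{equation}\label{packet}
\partial_t\omega=\curl\bigl((w+h)\times\omega\bigr),\qquad w=\BS\omega.
\end{equation}
\end{definition}

A field given only on $[0,t_1]$ is extended constantly in time. When two fields $h,\bar h$ are compared, $\delta(t)$ is a nondecreasing bound for $|h(t)-\bar h(t)|_n$.

To each $h$ we shall attach an ordinary differential equation \eqref{ode} in a Hilbert space $X=X^=\oplus X^{\ne}$, with norm $\|\cdot\|$. Its solutions $W=W^=+W^{\ne}$ are called \emph{profiles}. They describe the deviation of a packet from a shear, and $W^{\ne}$ is the transverse wave. The seminorm $[W]\le\|W^{\ne}\|$ is the $L^2$ norm of the main vorticity component of this wave. A triple $(h,\omega,W)$ is a \emph{controlled packet} on $[0,t_1]$ if $\omega(0)$ and $W(0)$ are \emph{matched} (Definition \ref{matched}) and
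\begin{equation}\label{control}
\|W(t)\|\le\eps^{1/11}\qquad\text{for }t\le t_1.
\end{equation}

\begin{proposition}\label{P1}
\emph{(a)} A controlled packet is supported in $B(x_n,r/20)$ and satisfies
\begin{gather*}
\|W^=\|\la\eps^{2/11},\qquad\|w\|_\infty\le CM\eps^4,\qquad\|\nabla w\|_\infty\le CM,\\
\|\omega(t)\|_\infty\ge M/2,\qquad\|\nabla_{x,t}\omega\|_\infty\le\eps^{-5},\qquad\|\omega(t)\|_{L^1}\le\eps^8/2.
\end{gather*}
\emph{(b)} If a controlled packet satisfies $\|W^{\ne}\|\la A\la[W]$ at time $3\tau$, it does so at all later times.

\noindent\emph{(c)} To each $h$ there correspond two controlled packets on $[0,T]$: the \emph{tuned} packet, with $\|W^{\ne}\|\le\eps_{n+1}^{20}$, and the \emph{pure} packet, with $W^{\ne}=0$. For both, $\omega$ and $W$ depend continuously on $h$ in the uniform norms.

\noindent\emph{(d)} For $a\in[\eps^{1/8},\eps^{1/10}]$ the initial values of a pure packet can be modified by a \emph{seed}, continuous in $a$, so that they remain matched and every controlled packet starting from them satisfies $\|W^{\ne}(t)\|\la a\la[W(t)]$.
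\end{proposition}

The second proposition describes the signal emitted by an excited packet.

\begin{proposition}\label{P2}
Let $(\bar h,\bar\omega,\bar W)$ be tuned or pure. Let $(h,\omega,W)$ be controlled on $[0,t_1]$, with the same initial values in the tuned case and with seeded ones in the pure case. Set $q(t)=\eps^{17}\int_0^t[W]^2$. Then there is $\mathsf q(t)=\sum_{k_2\ne0}q_k(t)\Pi_k$, with $q_k\ge0$ and $\sum q_k=q$, such that for all smooth $\psi$
\[
\Bigl|\int(\omega-\bar\omega)(t)\cdot\psi-\mathsf q(t):\nabla\curl\psi(x_n)\Bigr|\le C\|\psi\|_{(n)}\bigl((t+\tau)q(t)+\eps^{52/3}+\eps^8\delta(t)\bigr).
\]
\end{proposition}

The third describes the response of a tuned packet to a signal.

\begin{proposition}\label{P3}
Let $(\bar h,\bar\omega,\bar W)$ be tuned. Let $(h,\omega,W)$ be controlled on $[0,t_1]$, $t_1\le3\tau$, with the same initial values, and let $\delta\le\eps$. Set
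\[
R(t)=\sup_{[0,t]}\|W^{\ne}-\bar W^{\ne}\|,\qquad\sigma_*=r_n^{-5}\eps_{n+1}^{52/3}.
\]
\emph{(a)} We have $\|\omega-\bar\omega\|_{L^1}\le\eps^4(\delta+R)$, and $R(t)\le\delta(t)$ for $t\le3\tau_{n+1}$.

\noindent\emph{(b)} Let $A\in[\eps_{n+1}^{1/8},\eps_{n+1}^{1/10}]$. Let $\sigma\ge0$ be nondecreasing, with $\sigma(t)\le\eps_{n+1}^{17-o(1)}A^2$ for all $t$ and $\sigma(t)\ge\eps_{n+1}^{17+o(1)}A^2$ for $t\ge4\tau_{n+1}$. Assume that on $[0,t_1]$, for all $j\in\Z$,
\begin{equation}\label{signal}
\delta\le C(\sigma+\sigma_*+R),\qquad-\Pi_{(j,1)}:\nabla(h-\bar h)(x_n)\ge C^{-1}\sigma-C(\sigma_*+R).
\end{equation}
Then $R(t_1)\le\eps_{n+1}^{-2/9-o(1)}A^2$. If $t_1=3\tau$, then also
\[
R(t_1)\ge\eps_{n+1}^{-2/9+o(1)}A^2\qquad\text{and}\qquad[W(t_1)]\ga R(t_1).
\]
The factor implicit in the last inequality does not depend on the terms $o(1)$ of the hypothesis.
\end{proposition}

\section{Preliminary geometric and spectral facts}\label{S3}

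\begin{lemma}\label{positive}
If $k_2,k_2'\ne0$, then $\tr\Pi_k\tr\Pi_{k'}+2\,\Pi_k:\Pi_{k'}\ge\frac78$.
\end{lemma}
\begin{proof}
We have $\tr\Pi_k\le0$, $(\Pi_k)_{11}\ge0$, $(\Pi_k)_{22}\le-\frac34$ and $|(\Pi_k)_{12}|\le\frac14$. The third row and column vanish.
\end{proof}

Given an ambient field, define $c(t)$, $F(t)$ and $g(t)$ by
\[
\dot c=h(c,t),\quad c(0)=x_n,\qquad\dot F=\nabla h(c,t)F,\quad F(0)=\Id,\qquad g=F^TF.
\]
Since $h$ is harmonic, on $B(x_n,r/4)$ we have $|\nabla h-S|\le Cc_0$ and $|\nabla^ih|\le C^{i+1}i!\,r^{1-i}$. The latter bound holds for $h-\bar h$ with an extra factor $\delta$. Hence $\det F=1$, $\dot g=2F^T\nabla h(c)F$, and
\begin{equation}\label{cF}
r^{-1}|c-x_n|+|F-\Id|\le Ct,\qquad r^{-1}|c-\bar c|+|F-\bar F|\le Ct\delta(t).
\end{equation}
Put $\kappa=(1+\tau)^{-1/2}$, $\xi_k=(k_1,\kappa k_2,0)$ and
\[
\mu(\xi)=\frac{g_{33}}{\xi\cdot g^{-1}\xi},\qquad d_k=\mu(e_1)-\mu(\xi_k),\qquad d=d_{(0,1)}.
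\]
For $\kappa=1$, the derivative of $d_k$ at $g=\Id$ in a trace free symmetric direction $E$ is $\Pi_k:E$. Therefore, uniformly in $k$,
\begin{equation}\label{dd}
d_k(t)-\bar d_k(t)=2\int_0^t\Pi_k:\nabla(h-\bar h)(x_n)+O\Bigl((t+\tau)\int_0^t\delta\Bigr).
\end{equation}
Since $\Pi_{(0,1)}:2S=1$, we can choose $c_0$ and $c_*$ so that on $[0,T]$
\[
d(0)=-\tau,\qquad\tfrac12\le\dot d\le2,\qquad|\dot d_k|\le C,\qquad\tfrac14\le d_k\le2\ \text{ if }k_2\ne0,\ |k|>1.
\]
Let $t_*\le2\tau$ be the time at which $d=-\tau^3$. On $\ell^2(\Z)$ consider
\[
(Jx)_j=\tfrac\kappa2(x_{j+1}-x_{j-1}),\qquad D_l=\operatorname{diag}(d_{(j,l)})_{j\in\Z},\qquad D=D_1.
\]

\begin{lemma}\label{spectral}
There is a function $\Gamma$, constant on $[t_*,T]$, with
\begin{equation}\label{Gamma}
\Gamma(0)=0,\quad0\le\dot\Gamma\le CM\tau,\quad\Gamma(t_*)\ge40L_{n+1},\quad\Gamma(5\tau_{n+1})=o(L_{n+1}),
\end{equation}
and a nondecreasing function $G=\Gamma+o(L)$, such that the following holds.

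\emph{(i)} If $\lambda\in[0,1]$, $l\ge1$ and $\dot x=\lambda lMJD_lx$, then $\|x(t)\|\le Le^{|G(t)-G(t')|}\|x(t')\|$ for all $t,t'$. If $l\ge2$, then $\|x(t)\|\le C\|x(t')\|$.

\emph{(ii)} There are real solutions of $\dot\phi=MJD\phi$ and of the adjoint equation $\dot\phi^*=MDJ\phi^*$ such that $J\phi^*=\phi$ and
\[
e^{-\Gamma}\la\|\phi\|\la e^{-\Gamma},\qquad\|\phi^*\|\la e^{-\Gamma},\qquad|\phi_j(t_*)|\le Le^{-|j|/L}e^{-\Gamma(t_*)}.
\]
The quantities $t_*$, $\Gamma$ and $\phi$ depend continuously on $h$.
\end{lemma}

\begin{proof}
The operator $JD_l$ is skew for the form $\langle D_lx,x\rangle$. For $l\ge2$ this form is equivalent to $\|x\|^2$, which settles that case. Let $l=1$ and $Q(x,x')=\langle Dx,x'\rangle$, $Q(x)=Q(x,x)$. It suffices to consider real sequences.

\step1{The unstable eigenvalue} Fix $t\le t_*$. The operator $JD$ exchanges sequences supported on even and on odd integers. On the latter, $Q$ is an equivalent scalar product for which $(JD)^2$ is self-adjoint. For such a sequence $p$, with $x=Dp$,
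\[
Q((JD)^2p,p)=-Q(JDp)=\frac{\kappa^2}4\Bigl(|d|(x_1-x_{-1})^2-\sum_{j\ne0\text{ even}}d_{(j,1)}(x_{j+1}-x_{j-1})^2\Bigr).
\]
This form is nonpositive on a hyperplane. So the positive spectrum of $(JD)^2$ on this space is at most one simple eigenvalue $\gamma^2$. The test sequence $x_j=\operatorname{sgn}(j)(1-c'|d|)^{|j|}$, $j$ odd, with $c'$ small and absolute, shows that it exists and that $\gamma\ge|d|/C$. If $\Sigma_0$ denotes the last sum, telescoping gives $x_{\pm1}^2\le C\|x\|\Sigma_0^{1/2}$, whence $\gamma\le C|d|$. We set $\Gamma(t)=M\int_0^{\min\{t,t_*\}}\gamma$. Since $M\tau^2=KL_{n+1}$ and $\tau_{n+1}/\tau\to0$, \eqref{Gamma} holds for $K$ large.

\step2{An adapted norm} Let $p_o$ be the eigenvector, with $Q(p_o)=1$, and let $p_e=\gamma^{-1}JDp_o$. Then $Q(p_e)=-1$, so $(p_e)_0\ne0$, and we fix the sign by $(p_e)_0>0$. The vectors $p_\pm=p_e\pm p_o$ satisfy $JDp_\pm=\pm\gamma p_\pm$. Write $x=a_+p_++a_-p_-+x^c$, with $x^c$ $Q$-orthogonal to $p_\pm$, and define
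\[
|x|_t^2=2a_+^2+2a_-^2+Q(x^c)=Q(x')+Q(x,p_e)^2,\qquad x'=x+Q(x,p_e)p_e.
\]
Let $Q_+$ be the part of $Q$ with $j\ne0$. From $Q(x',p_e)=0$, $Q(p_e)=-1$ and Cauchy--Schwarz we get
\[
|d|(x_0')^2\le\frac{Q_+(p_e)}{1+Q_+(p_e)}\,Q_+(x').
\]
Since $\|p_e\|\le C/\gamma$ and $|d|\ge\tau^3$, it follows that $|\cdot|_t$ is a norm, equivalent to $\|\cdot\|$ with constants $\tau^{-C}$. The eigenvalue $\gamma^2$ is isolated by a gap at least $\tau^6/C$. So the Riesz formula shows that $p_\pm$ are $C^1$ in $t$, with derivatives at most $\tau^{-C}$, and continuous in $h$. All these exponents are absolute. For $\beta$ small, the solutions in (i) therefore satisfy
\begin{equation}\label{modes}
|\dot a_\pm\mp\lambda M\gamma a_\pm|\le L^{1/3}|x|_t,\qquad\Bigl|\frac d{dt}Q(x^c)\Bigr|\le L^{1/3}|x|_t^2.
\end{equation}

\step3{Proof of \emph{(i)}} For $t\le t_*$, \eqref{modes} gives $|\frac d{dt}\log|x|_t|\le M\gamma+CL^{1/3}$. While $|d|\le\tau^3$ we use $\|\dot x\|\le CM\|x\|$. When $d\ge\tau^3$, the form $Q$ is positive and $|\frac d{dt}Q(x)|\le C\tau^{-3}Q(x)$. The changes of norm cost a factor $\tau^{-C}\le L$. Thus (i) holds with
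\[
G(t)=\Gamma(t)+C\int_0^t\bigl(M\mathbf 1_{\{|d|\le\tau^3\}}+L^{1/3}\bigr),
\]
and $G-\Gamma=o(L)$ because $M\tau^3=K(n+1)\tau L$.

\step4{Proof of \emph{(ii)}} Take $\phi(t_*)=e^{-\Gamma(t_*)}p_-$ and $\phi^*(t_*)=-\gamma^{-1}D\phi(t_*)$. Then $J\phi^*$ and $\phi$ solve the same equation and agree at $t_*$. Part (i) and duality give the upper bounds on the norms, and the lower bound for $t\ge t_*$.

Since $M\gamma\ge M\tau^3/C\gg L^{1/3}$, \eqref{modes} shows that the cone $2a_+^2+Q(x^c)\le2a_-^2$ is invariant backward in time on $[0,t_*]$. In this cone $\frac d{dt}\log|a_-|=-M\gamma+O(L^{1/3})$. This gives the lower bound for $t\le t_*$.

Finally $|(p_-)_j|=|(p_+)_j|$, and $x=Dp_+$ satisfies $\gamma\sum_{j\ge i}x_j^2/d_{(j,1)}=-\frac\kappa2x_ix_{i-1}$ for $i\ge1$. So $\sum_{j\ge i}x_j^2$ decreases by a factor $1+\gamma/C$ when $i$ increases by $2$. The same holds for negative indices, and the pointwise bound follows.
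\end{proof}

\section{Construction of the packets}\label{S4}

\subsection{Change of variables}
Set $x=c(t)+\eps^4F(t)z$, $y=\eps z$, $\omega=F\Omega$, $w=\eps^4FU$ and $m=\BS\Omega$. The packet will have wavelength about $\eps^4$ and diameter about $\eps^3$. In the variable $z$ we have $\div U=0$ and $\curl(gU)=\Omega$. Hence $U=Pm$, where $P$ is the multiplier
\[
P(\xi)=g^{-1}-\frac{g^{-1}\xi\otimes g^{-1}\xi}{\xi\cdot g^{-1}\xi},
\]
which annihilates gradients. As long as $\Omega$ is supported in $\{|y|<5\}$, \eqref{packet} is equivalent to
\begin{equation}\label{meq}
\partial_tm=\mathbb P\bigl((Pm+f)\times\curl m\bigr),
\end{equation}
where
\[
f=\chi(y/5)\,\eps^{-4}F^{-1}\bigl(h(c+\eps^3Fy)-h(c)-\eps^3\nabla h(c)Fy\bigr).
\]
Let $s=\lceil L^{1/2}\rceil$ and $\Lambda=e^{L^{3/4}}$. These are chosen so that, for each fixed $C$,
\begin{equation}\label{scales}
L^{Cs}\la1,\qquad\Lambda^C\la1,\qquad\Lambda^{-s}\le e^{-L^{5/4}},\qquad\text{while }\ L\le M\le L^{11/10}.
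\end{equation}
Taylor's formula and \eqref{cF} give $\|f\|_{H^s_y}\la\eps^2$ and $\|f-\bar f\|_{H^s_y}\la\eps^2\delta$.

\subsection{Doubling the variables}
We use functions $\varphi(y,\vt)$ on $\R^3\times\T^2$, with normalized measure on $\T^2$ and Fourier variables $(\xi',k)$. Put $\varphi^\sharp(z)=\varphi(\eps z,z_1,\kappa z_2)$. A multiplier in $z$ acts on $\varphi$ through its symbol at $\xi=\xi_k+\eps\xi'$. In particular $\nabla_z$ becomes $\nabla_0+\eps\nabla_y$, where $\nabla_0=(\partial_{\vt_1},\kappa\partial_{\vt_2},0)$. By Sobolev embedding in $\vt$, $\|\varphi^\sharp\|_{H^5}\le C\eps^{-3/2}\|\varphi\|_{H^7}$. Let $\TT$ be the projection on the frequencies $|(\xi',k)|\le\Lambda$.

Consider triples $Z=(\zeta,\pi,b)$, where $\zeta,\pi$ are real functions with zero mean in $\vt$ and $b=b(y)\in\R^3$. The formula
\[
\mathbf m(Z)=e_3\times\nabla_0\Delta_0^{-1}\zeta+\sqrt\eps\,(\pi e_3+b)
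\]
parametrizes the fields with $\nabla_0\cdot\mathbf m=0$, and $\zeta=(\nabla_0\times\mathbf m)_3$. A field $\varphi$ with frequencies at most $2\Lambda$ is brought to this form, by subtracting a $z$-gradient, through the multiplier
\[
\widehat{\mathcal G\varphi}=\hat\varphi-\xi\,\frac{\xi_k\cdot\hat\varphi}{\xi_k\cdot\xi}\quad(k\ne0),\qquad\widehat{\mathcal G\varphi}=\hat\varphi\quad(k=0).
\]
For $Z=\TT Z$ define $\mathcal F(Z)$ by
\[
\mathbf m(\mathcal F(Z))=\mathcal G\bigl((P\mathbf m(Z)+\TT f)\times\curl\mathbf m(Z)\bigr).
\]

We now extract the main part of $\mathcal F$. On the right hand side drop $f$, replace $\curl$ by $\nabla_0\times$, and replace $\xi$ by $\xi_k$ in $P$ and $\mathcal G$ for $k\ne0$. For $k=0$ keep the bounded symbol $P(\xi')$. By \eqref{scales}, this changes the right hand side by linear and bilinear maps of norm $\la\eps$ on $H^s$. What remains is, up to a $\nabla_0$-gradient, $\mathsf U\times\mathsf O$, where $\nabla_0\cdot\mathsf U=0$ and
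\[
\mathsf O=\nabla_0\times(g\mathsf U)=\zeta e_3+\sqrt\eps\,\nabla_0\pi\times e_3.
\]
Since $\mathsf U\times\mathsf O=\frac12\nabla_0(\mathsf U\cdot g\mathsf U)-\mathsf U\cdot\nabla_0(g\mathsf U)$, its mean in $\vt$ vanishes. Its third component is $-\sqrt\eps\,\mathsf U\cdot\nabla_0\pi$. The third component of its $\nabla_0$-curl is $-\mathsf U\cdot\nabla_0\zeta+\mathsf O\cdot\nabla_0\mathsf U_3$, and the last term carries a factor $\sqrt\eps$. Up to terms with the same factor, $\mathsf U$ equals
\[
\mathsf U[\zeta]=\sum_{k\ne0}iu_k\,\zeta_k(y)e^{ik\cdot\vt},\qquad u_k=\frac{\xi_k\times ge_3}{\xi_k\cdot g^{-1}\xi_k}.
\]
We conclude that
\begin{equation}\label{F}
\mathcal F(Z)=\QQ(Z,Z)+\mathcal E(Z),\qquad\QQ(Z,\tilde Z)=-\bigl(\mathsf U[\zeta]\cdot\nabla_0\tilde\zeta,\ \mathsf U[\zeta]\cdot\nabla_0\tilde\pi,\ 0\bigr).
\end{equation}
Here $\mathcal E$ is the sum of a linear and a quadratic map, both of norm $\la\sqrt\eps$ on $\TT H^s$. For two ambient fields these maps differ by $\tO(\sqrt\eps\,\delta)$. All the maps commute with translations in $\vt$.

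\subsection{The profile equation}
Let $X$ be the space of triples in $H^s$ containing only modes with $|k_2|\le2\Lambda$. Let $X^=$ and $X^{\ne}$ be the subspaces $k_2=0$ and $k_2\ne0$, and let $[W]$ be the $L^2$ norm of the first component of $W^{\ne}$. The shear is
\[
Z^\circ=(M\chi(y)\cos\vt_1,\,0,\,0).
\]
Put $\LL W=\QQ(Z^\circ,W)+\QQ(W,Z^\circ)$. The horizontal part of $u_k$ is $\mu(\xi_k)(\kappa k_2,-k_1)$. So, if $\mathsf D$ is the multiplier $d_k$,
\[
\LL(W_1,W_2,W_3)=-\kappa M\chi(y)\sin\vt_1\,\partial_{\vt_2}\bigl(\mathsf DW_1,\ \mu(e_1)W_2,\ 0\bigr).
\]
Thus $\LL$ vanishes on $X^=$ and preserves $k_2$, and on $X$ we have $\|\LL\|\la1$ and $\|\LL-\bar\LL\|\la\delta$. A \emph{profile} is a solution in $X$ of
\begin{equation}\label{ode}
\dot W=\LL W+\mathcal N(W),\qquad\mathcal N(W)=\QQ(\TT W,\TT W)+\mathcal E\bigl(\TT(Z^\circ+W)\bigr).
\end{equation}
By translation invariance, $\mathcal N^{\ne}$ vanishes on $X^=$. Hence
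\begin{equation}\label{N}
\|\mathcal N^=(W)\|\la\sqrt\eps+\|W\|^2,\qquad\mathcal N^{\ne}(W)=\mathcal A(W)W^{\ne},\quad\|\mathcal A(W)\|\la\sqrt\eps+\|W\|,
\end{equation}
with $\mathcal A$ affine in $W$. If $W$ and $\bar W$ satisfy \eqref{control}, then
\begin{equation}\label{Ndiff}
\begin{aligned}
\|\mathcal N(W)-\bar{\mathcal N}(\bar W)\|&\la\eps^{1/11}(\|W-\bar W\|+\delta),\\
\|\mathcal A(W)-\bar{\mathcal A}(\bar W)\|&\la\|W-\bar W\|+\eps^{1/11}\delta.
\end{aligned}
\end{equation}

\begin{lemma}\label{propagator}
The propagator of $\LL$ satisfies $\|\Phi(t,t')\|\la e^{|\Gamma(t)-\Gamma(t')|}$ for all $t,t'$, both in $L^2$ and in $X$. On the modes with $k_2$ even, $\|\Phi(t,t')\|\la1$.
\end{lemma}
\begin{proof}
On the second component $\LL$ is skew in $L^2$. On the first, for fixed $y$ and $k_2=l$, it is $\chi(y)lMJD_l$. Negative $l$ are obtained by conjugation. So Lemma \ref{spectral} gives the $L^2$ bound $Le^{|G(t)-G(t')|}$.

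Let $\dot W=\LL W$ with $\|W(t')\|=1$. Let $N_i$ be the supremum of $e^{-|G(t)-G(t')|}\|\partial W(t)\|_{L^2}$ over $t$ and over the derivatives $\partial$ of order $i$ in $(y,\vt_1)$ and of order at most $s-i$ in $\vt_2$. The derivative $\partial_{\vt_2}$ commutes with $\LL$. In the commutator with $\partial$, a number $j\ge1$ of derivatives falls on $M\chi\sin\vt_1$, and one $\partial_{\vt_2}$ is added to $W$. Duhamel's formula gives $N_i\le L+\sum_{j=1}^iL^{Cj}N_{i-j}$. Hence $N_i\le L^{C'(i+1)}\la1$. For even $k_2$ the same proof applies with $G=0$.
\end{proof}

\subsection{Correction to an exact solution}
Given a profile and a solution of \eqref{meq}, put
\[
Z=\TT(Z^\circ+W),\qquad m_Z=\mathbf m(Z)^\sharp,\qquad\rho=m-\mathbb Pm_Z.
\]

\begin{definition}\label{matched}
The values $\omega(0)$ and $W(0)$ are \emph{matched} if $\Omega(0)$ is supported in $\{|y|\le3\}$, $\|\rho(0)\|_{H^5}\le e^{-L^{6/5}}$ and $\|W^=(0)\|\le\eps^{2/11}$.
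\end{definition}

\begin{lemma}\label{exact}
Let $W$ be a profile satisfying \eqref{control}. Let $m(t_0)$, with $t_0\in[0,t_1]$, be smooth and such that $\|\rho(t_0)\|_{H^5}\le e^{-L^{6/5}}$. Then the solution of \eqref{meq} exists on $[0,t_1]$ and
\begin{equation}\label{rho}
\|\rho(t)\|_{H^5}\le e^{CM}\bigl(\|\rho(t_0)\|_{H^5}+e^{-L^{5/4}}\bigr).
\end{equation}
Two controlled packets with the same initial values satisfy
\begin{equation}\label{rhodiff}
\|\rho(t)-\bar\rho(t)\|_{H^3}\le\delta(t)+\sup_{[0,t]}\|W-\bar W\|.
\end{equation}
\end{lemma}
\begin{proof}
Since $\QQ(\TT Z^\circ,\TT Z^\circ)=0$,
\begin{equation}\label{res}
\dot Z-\mathcal F(Z)=-(1-\TT)\dot W+\LL W-\QQ(\TT Z^\circ,\TT W)-\QQ(\TT W,\TT Z^\circ).
\end{equation}
After expanding $\LL W$, each term contains $1-\TT$ applied to a function of $H^s$ norm $\la1$. So \eqref{res} is $\tO(\Lambda^{-s})$ in $H^7$, and so is $(f-\TT f)\times\curl\mathbf m(Z)$. Therefore
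\[
\partial_t\rho=\mathbb P\bigl((Pm_Z+f+P\rho)\times\curl\rho+P\rho\times\curl m_Z+\mathsf r\bigr),\qquad\|\mathsf r\|_{H^5}\le\eps^{-2}\Lambda^{-s}.
\]
For the same reason $\|\mathsf r-\bar{\mathsf r}\|_{H^5}\le\eps^{-2}\Lambda^{-s}(\delta+\|W-\bar W\|)$.

Since $\|Z\|_{H^{12}}\le CM$, the fields $Pm_Z+f$ and $\curl m_Z$ are bounded by $CM$ in $W^{7,\infty}$. On divergence free fields $\langle P\rho,\rho\rangle$ is equivalent to $\|\rho\|_{L^2}^2$. Moreover $\curl\rho=\curl(gP\rho)$ and $\div P\rho=0$, so an integration by parts gives, for any field $Y$,
\[
|\langle P\rho,Y\times\curl\rho\rangle|\le C\|\nabla Y\|_\infty\|\rho\|_{L^2}^2.
\]
Apply this to the derivatives of $\rho$ up to order $5$ and use the usual commutator estimates. While $\|\rho\|_{H^5}\le1$, the resulting norm has time derivative at most $CM\|\rho\|_{H^5}+C\|\mathsf r\|_{H^5}$ in absolute value. With \eqref{scales} this proves existence and \eqref{rho}.

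The difference $\rho'=\rho-\bar\rho$ vanishes at $t=0$ and solves
\[
\partial_t\rho'=\mathbb P\bigl((U+f)\times\curl\rho'+P\rho'\times\curl(m_Z+\bar\rho)+\mathsf r'\bigr),
\]
where $\|\mathsf r'\|_{H^3}\le\eps^{-3}(\|\bar\rho\|_{H^5}+\Lambda^{-s})(\delta+\|W-\bar W\|)$. The same estimate in $H^3$ gives \eqref{rhodiff}, because $CM-L^{6/5}\to-\infty$.
\end{proof}

\section{Proof of the main amplification step}\label{S5}

For a real sequence $x$ let
\[
\iota x=\Bigl(\chi(2y)\sum_jx_j\cos(j\vt_1+\vt_2),\,0,\,0\Bigr).
\]
Then $\langle\iota x,\iota x'\rangle_{L^2}=c_1\langle x,x'\rangle$ with $c_1>0$ absolute. Since $\chi=1$ on the support of $\chi(2\,\cdot)$, we have $\LL\iota x=\iota(MJDx)$, and the $L^2$ adjoint satisfies $\LL^*\iota x=-\iota(MDJx)$.

\subsection{Proof of Proposition \ref{P1}}
(a) The bound on $W^=$ follows from \eqref{N}. By Lemma \ref{exact}, $\|U\|_{C^2}\le CM$ and $\Omega=(M\chi\cos\vt_1)^\sharp e_3+o(1)$ uniformly. The support of $\Omega$ is transported by $U+f$, so it moves by at most $CM\eps$ in the variable $y$. Hence $\omega$ is supported in $B(c(t),5\eps^3)$. The remaining claims follow by scaling, from \eqref{cF} and from \eqref{packet}.

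(b) On $[3\tau,T]$ the function $\Gamma$ is constant. By \eqref{N} and Lemma \ref{propagator},
\[
W^{\ne}(t)=\Phi(t,3\tau)W^{\ne}(3\tau)+\tO(\eps^{1/11}A).
\]
The claim follows, since $\Phi$ acts on each component separately and its inverse has $L^2$ norm $\la1$.

(c) For the pure packet let $\alpha=0$. For the tuned packet let
\begin{equation}\label{alpha}
\alpha=e^{-\Gamma(t_*)}\eps_{n+1}^{-17-2/9}\le\eps_{n+1}^{22}.
\end{equation}
We prescribe the values at time $t_*$:
\[
W(t_*)=\alpha\,\iota\phi(t_*),\qquad\Omega(t_*)=\curl\,\mathbf m\bigl(Z^\circ+W(t_*)\bigr)^\sharp.
\]
By Lemmas \ref{spectral}(ii) and \ref{propagator}, $\|\iota\phi(t)\|\la e^{-\Gamma(t)}$. Also $\|\Phi(t,t')\|e^{-\Gamma(t')}\la e^{-\Gamma(t)}$ whenever $t'$ lies between $t$ and $t_*$. So Duhamel's formula from $t_*$, \eqref{N} and a continuity argument give, on all of $[0,T]$,
\begin{equation}\label{tuned}
\|W^=\|\la\sqrt\eps,\qquad W^{\ne}=\alpha\,\iota\phi+\tO(\eps^{1/11}\alpha e^{-\Gamma}).
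\end{equation}
The field $\Omega(t_*)$ is smooth and supported in $\{|y|\le2\}$, and $\|\rho(t_*)\|_{H^5}\le\eps^{-2}\Lambda^{-s}$. By Lemma \ref{exact} the packet exists on $[0,T]$, with $\|\rho\|_{H^5}\le e^{CM-L^{5/4}}$, and its initial values are matched. The time $t_*$, the data, and the coefficients of \eqref{meq} and \eqref{ode} are continuous in $h$. Hence so are $\omega$ and $W$.

(d) Add $Y$ to $W(0)$ and $\curl\mathbf m(Y)^\sharp$ to $\Omega(0)$, where
\begin{equation}\label{seed}
Y=\Bigl(\chi(y)\Bigl(a\cos2\vt_2-\frac{a^2}{2M}\cos\vt_1\Bigr),\,0,\,0\Bigr).
\end{equation}
This changes $\rho(0)$ by at most $\eps^{-2}\Lambda^{-s}$ and $W^=(0)$ by $\tO(\eps^{1/5})$, so the values remain matched. Equation \eqref{ode} preserves the space of modes with $k_2$ even. On this space $\|\Phi\|\la1$, so the proof of (b) applies from time $0$.\qed

\subsection{Proof of Proposition \ref{P2}}
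\step1{The stress} Let $\Sigma=\int_{\R^3}w\otimes w\,dx$ and $\mathsf T_k=Fu_k\otimes Fu_k$, and let $\zeta$ be the first component of $Z$. Different modes $k$ of $m_Z$ have disjoint spectra in $z$. So Plancherel's theorem and \eqref{rho} give
\[
\eps^{-17}\Sigma=\sum_k\|\zeta_k\|_{L^2_y}^2\mathsf T_k+\tO(\sqrt\eps).
\]
The main term of \eqref{F} transports $\zeta$. So by \eqref{res} we have $\sum_k\|\zeta_k(t)\|_{L^2_y}^2=E+\tO(\sqrt\eps)$, where $E=\|\zeta(0)\|_{L^2}^2$. We use this to subtract $\mathsf T_{(1,0)}$ from each $\mathsf T_k$. The modes $(\pm1,0)$ drop out. The other modes with $k_2=0$ contribute $O(\|W^=\|^2)=\tO(\eps^{4/11})$. For $k_2\ne0$ we have $\mathsf T_k-\mathsf T_{(1,0)}=\Pi_k+O(t+\tau)$. Thus
\[
\eps^{-17}\Sigma=E\,\mathsf T_{(1,0)}+\sum_{k_2\ne0}\|(W_1)_k\|_{L^2_y}^2\bigl(\Pi_k+O(t+\tau)\bigr)+\tO(\eps^{4/11}).
\]
The same formula holds for $\bar\Sigma$, and there the sum is absorbed by the error. In the tuned case $E=\bar E$. In the seeded case the terms of order $a^2$ cancel by the choice \eqref{seed}, so $|E-\bar E|\la a^4+\sqrt\eps$. Setting $q_k=\eps^{17}\int_0^t\|(W_1)_k\|^2_{L^2_y}$, we obtain
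\begin{equation}\label{stress}
\Sigma-\bar\Sigma=\dot{\mathsf q}+O(t+\tau)\dot q+\tO\bigl(\eps^{17}(\eps^{4/11}+\delta)\bigr),\qquad|\bar\Sigma|\la\eps^{17}.
\end{equation}

\step2{The moments} Assume $\|\psi\|_{(n)}=1$ and fix $t$. For $t'\le t$ let $\psi_{t'}$ be the pull-back of the $1$-form $\psi$ by the flow of $h$ from time $t'$ to time $t$. On $B_n$ we have $|\nabla^i\psi_{t'}|\le Cr^{2-i}$ for $i\le6$. For $i\le2$ we also have
\begin{equation}\label{psi}
|\nabla^i(\psi_{t'}-\psi)|\le Ctr^{2-i},\qquad|\nabla^i(\psi_{t'}-\bar\psi_{t'})|\le C\delta(t)r^{2-i}.
\end{equation}
By \eqref{packet}, $\frac d{dt'}\int\omega\cdot\psi_{t'}=\int(w\times\omega)\cdot\curl\psi_{t'}$. Expand $\curl\psi_{t'}$ to first order at $c(t')$. The remainder contributes $\tO(\eps^4\eps^6\eps^9)$. The affine part is divergence free, $w\times\omega=\frac12\nabla|w|^2-\div(w\otimes w)$, and $w=O(|x|^{-3})$ at infinity. Therefore
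\[
\int\omega(t)\cdot\psi=\int\omega(0)\cdot\psi_0+\int_0^t\Sigma(t'):\nabla\curl\psi_{t'}(c(t'))\,dt'+\tO(\eps^{19}).
\]
Subtract the same identity for $\bar\omega$. The time integrals give the asserted expression by \eqref{stress}, \eqref{psi} and \eqref{cF}. Next, $|\int\bar\omega(0)\cdot(\psi_0-\bar\psi_0)|\le C\eps^8\delta$. In the seeded case there remains
\[
\int(\omega-\bar\omega)(0)\cdot\psi_0=\eps^4\int\mathbf m(Y)^\sharp\cdot\curl\psi_0\,dx.
\]
The integrand is supported in a volume $C\eps^9$, and $\mathbf m(Y)$ has zero mean in $\vt$. Each integration by parts gains a factor $\eps$, and five of them give the bound $\tO(\eps^{18})$.\qed

\subsection{Proof of Proposition \ref{P3}}
Here $\Gamma,\phi,\phi^*,\alpha$ and $t_*$ refer to $\bar h$. Put
\[
H=W^{\ne}-\bar W^{\ne},\qquad I(t)=\int_0^te^{-2\Gamma}\delta.
\]

\step1{Upper bounds} By \eqref{Ndiff} and Gronwall's lemma, $\|W^=-\bar W^=\|\la\eps^{1/11}(\delta+R)$. Next,
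\[
\dot H=\LL H+(\LL-\bar\LL)\bar W^{\ne}+\mathcal A(W)H+\bigl(\mathcal A(W)-\bar{\mathcal A}(\bar W)\bigr)\bar W^{\ne}.
\]
Using $\delta\le\eps$, \eqref{N}, \eqref{Ndiff} and \eqref{tuned}, we find
\begin{equation}\label{H}
\dot H=\bar\LL H+\alpha M\,\iota\bigl(J(D-\bar D)\phi\bigr)+\tO\bigl(\eps^{1/11}(R+\alpha e^{-\Gamma}\delta)\bigr).
\end{equation}
The second term is $\tO(\alpha e^{-\Gamma}\delta)$. Since $e^{-\Gamma(t)}R(t)\le\sup_{[0,t]}e^{-\Gamma}\|H\|$, Duhamel's formula yields
\begin{equation}\label{upper}
R(t)\la\alpha e^{\Gamma(t)}I(t).
\end{equation}
For $t\le3\tau_{n+1}$ this gives $R\le\delta$, by \eqref{Gamma} and \eqref{alpha}. Moreover $\|\Omega-\bar\Omega\|_\infty\la\delta+R$ by \eqref{rhodiff}. Now $\omega=F\Omega(\eps^{-4}F^{-1}(x-c))$ is supported in a volume $C\eps^9$. With \eqref{cF} we get $\|\omega-\bar\omega\|_{L^1}\la\eps^5(\delta+R)$, which proves (a).

Under the assumptions of (b), let $I_0=\int_0^{t_1}e^{-2\Gamma}\sigma$ and $I=I(t_1)$. By \eqref{upper},
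\begin{equation}\label{feedback}
\int_0^{t_1}e^{-2\Gamma}R\la\alpha I.
\end{equation}
So \eqref{signal} gives $I\le C(I_0+\sigma_*)$. Observe that $\sigma_*\le\eps_{n+1}^{17+1/13}A^2$. The upper bound on $R(t_1)$ now follows from \eqref{upper} and \eqref{alpha}.

\step2{Lower bound} Let $t_1=3\tau$. Integrating over $[4\tau_{n+1},5\tau_{n+1}]$ and using \eqref{Gamma}, we get $I_0\ge\eps_{n+1}^{17+o(1)}A^2$. Hence $\sigma_*\le\eps_{n+1}^{1/14}I_0$ and $I\le CI_0$.

We pair \eqref{H} with $\iota\phi^*$, which solves the adjoint linear equation. Since $J$ is skew and $J\phi^*=\phi$, we obtain, using \eqref{upper} for the error,
\begin{equation}\label{pair}
\langle H,\iota\phi^*\rangle_{L^2}(t_1)=c_1\alpha M\int_0^{t_1}\sum_j\bigl(\bar d_{(j,1)}-d_{(j,1)}\bigr)\phi_j^2\,dt+\tO(\eps^{1/11}\alpha I_0).
\end{equation}
By \eqref{dd} and \eqref{signal}, for all $j$,
\[
\bar d_{(j,1)}(t)-d_{(j,1)}(t)\ge C^{-1}\int_0^t\sigma-C\bigl(\sigma_*+R(t)\bigr).
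\]
By \eqref{feedback}, the contribution of the negative term is absorbed by the error in \eqref{pair}. The positive term contributes
\[
\ga\alpha\int_0^{t_1}\sigma(t')\int_{t'}^{t_1}e^{-2\Gamma(t)}\,dt\,dt'\ga\alpha\int_0^{t_1-1/M}e^{-2\Gamma}\sigma,
\]
because $\dot\Gamma\le M$. On $[t_1-1/M,t_1]$ we have $e^{-2\Gamma}\le\eps_{n+1}^{80}$, so the last integral is at least $I_0/2$. Dividing \eqref{pair} by $\|\phi^*(t_1)\|$ and recalling \eqref{upper},
\[
R(t_1)\ge[H(t_1)]\ga\alpha e^{\Gamma(t_*)}I_0\ga R(t_1).
\]
Both remaining claims follow from \eqref{alpha} and $\|\bar W^{\ne}\|\le\eps_{n+1}^{20}$.\qed

\section{Construction of the initial data}\label{S6}

We work in the frame of the particle which starts at the origin. If $\omega$ solves
\begin{equation}\label{frame}
\partial_t\omega=\curl(\BS_0\omega\times\omega)\qquad\text{on }\T^3,
\end{equation}
and $\langle V\rangle$ is the mean of $V$, then
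\begin{equation}\label{unframe}
v(x,t)=\langle V\rangle+\BS_{\rm per}\omega(x-\mathsf x(t),t),\qquad\mathsf x(t)=\int_0^t\bigl(\langle V\rangle+\BS_{\rm per}\omega(0,t')\bigr)dt',
\end{equation}
solves the Euler equations.

\begin{lemma}\label{background}
If $c_*$ is small, there are $\ell>0$ and a smooth divergence free $V'$, with the same mean as $V$ and $\|V'-V\|_{C^\theta}<\eta/2$, such that the solution $\omega^\circ$ of \eqref{frame} with datum $\curl V'$ is smooth on $[0,T]$, vanishes on $B(0,3\ell)$, and satisfies $|\nabla\BS_0\omega^\circ(0,t)-S|\le c_0/4$.
\end{lemma}
\begin{proof}
Near the origin let $Y=V(0)+Sx-V$ and $\Psi(x)=\int_0^1Y(\lambda x)\times\lambda x\,d\lambda$, so that $\curl\Psi=Y$. Set $V'=V+\curl(\chi(x/4\ell)\Psi)$. Then $V'=V(0)+Sx$ on $B(0,4\ell)$. The field $\Psi$ vanishes to second order at $0$, and $|\nabla^2\Psi(0)|$ is bounded by an absolute constant. So, for small $\ell$,
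\[
\|V'-V\|_{C^\theta}\le C\ell^{1-\theta},\qquad\|V'-V\|_{H^i}\le C\ell^{5/2-i}\quad(i=2,3),
\]
with $C$ absolute. By interpolation, $V'$ is bounded in $B^{5/2}_{2,1}$ by an absolute constant.

Smooth Euler flows obey $\|v(t)\|_{B^{5/2}_{2,1}}\le\|v(0)\|_{B^{5/2}_{2,1}}\exp(C\int_0^t\|\nabla v\|_\infty)$, and persist while this integral is finite (see \cite[Chapter 7]{BCD}; the periodic case is identical). The space $B^{3/2}_{2,1}\subset L^\infty$ is an algebra preserved by the Riesz transforms. Hence the solution with datum $V'$ exists for an absolute time, with absolute bounds on $\nabla v$ and $\nabla^2p$. Along a trajectory $\frac d{dt}\nabla v=-(\nabla v)^2-\nabla^2p$, and the support of the vorticity is transported. The lemma follows.
\end{proof}

Fix $N>n_0$. Suppose we are given continuous divergence free fields $\omega_n$, $n_0\le n\le N$, with
\begin{equation}\label{small}
\operatorname{supp}\omega_n(t)\subset B_n,\qquad\|\omega_n(t)\|_{L^1}\le\eps_n^8.
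\end{equation}
Let $h_b=\sum_n\BS_0\omega_n$ on $\T^3\setminus B(0,\ell)$. Define the background vorticity $\omega_b$ and the fields $h_n$ by
\begin{align}
&\partial_t\omega_b=\curl\bigl((\BS_0\omega_b+h_b)\times\omega_b\bigr),\qquad\omega_b(0)=\curl V',\label{omegab}\\
&h_n=\BS_0\Bigl(\omega_b+\sum_j\omega_j\Bigr)-\BS\omega_n\qquad\text{on }B_n^*.\label{hn}
\end{align}

The contribution of $\omega_j$ to a component of $r_n^{-1}h_n(x)$, $\nabla h_n(x_n)$, $h_b(x)$ or $\nabla h_b(x)$ has the form
\begin{equation}\label{kernel}
\int\omega_j\cdot\psi,\qquad\|\psi\|_{(j)}\le Cr_j^{-5},\qquad\text{and so is at most }Cr_j^{-3}\|\omega_j\|_{L^1}.
\end{equation}
Indeed, the periodic kernel is homogeneous of degree $-2$ up to a smooth term. The ball $B_j^*$ has distance at least $r_j/8$ from the origin and from the other balls. For $j=n$ the singular part is removed in \eqref{hn}. For $j<n$ the factor $r_n^{-1}$ is compensated by $\BS_0\omega_j(0)=0$.

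As $n_0\to\infty$, $h_b$ tends to zero in every $C^i$. So, by the standard energy estimates, $\omega_b$ exists on $[0,T]$, is $o(1)$-close to $\omega^\circ$ in $H^5$, and vanishes on $B(0,2\ell)$. For two choices of $(\omega_n)$, the $L^2$ estimate and harmonicity give
\begin{equation}\label{bdiff}
\|\BS_0(\omega_b-\bar\omega_b)(t)\|_{C^1(B(0,\ell))}\le C\|(\omega_b-\bar\omega_b)(t)\|_{L^2}\le C\int_0^t\|h_b-\bar h_b\|_{C^1}.
\end{equation}
By Lemma \ref{background} and \eqref{kernel}, every $h_n$ is an ambient field if $n_0$ is large.

\begin{proposition}\label{reference}
For every $N>n_0$ there is a solution $\bar\omega=\bar\omega_b+\sum_{n=n_0}^N\bar\omega_n$ of \eqref{frame} on $[0,T]$, smooth in $x$ and satisfying \eqref{small}--\eqref{hn}, in which $\bar\omega_n$ is the tuned packet of $\bar h_n$ for $n<N$ and $\bar\omega_N$ is the pure packet of $\bar h_N$.
\end{proposition}
\begin{proof}
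Consider the families of divergence free fields which satisfy \eqref{small} and in which $\omega_n$ is $\eps_n^{-5}$-Lipschitz in $(x,t)$. They form a convex set, compact for uniform convergence. To such a family associate the fields $h_n$, and then their tuned packets for $n<N$ and the pure packet for $n=N$. By \eqref{kernel}, \eqref{bdiff} and Proposition \ref{P1}(a),(c), this is a continuous map of the set into itself. Schauder's theorem gives a fixed point. Adding \eqref{omegab} and the equations \eqref{packet} gives \eqref{frame}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S7}

\step0{A family of smooth solutions} Fix $N$ and let $\bar\omega$ be given by Proposition \ref{reference}. For $a\in\mathcal I_N=[\eps_N^{1/8},\eps_N^{1/10}]$, add the seed of amplitude $a$ to the $N$-th packet of $\bar\omega(0)$, and let $\omega$ be the classical solution of \eqref{frame} with this datum. Transporting each piece of the datum separately, we write $\omega=\omega_b+\sum\omega_n$. While \eqref{small} holds, $\omega_n$ is a packet in the ambient field \eqref{hn}. Let $W_n$ be the profile in this field with initial value $\bar W_n(0)$, seeded if $n=N$.

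Let $t^\sharp(a)\le T$ be the largest time up to which the solution exists and \eqref{small} and \eqref{control} hold for all $n$. Proposition \ref{P1}(a) improves \eqref{small} strictly and bounds the velocity gradient. So $t^\sharp<T$ is possible only if some packet \emph{saturates}, that is, reaches equality in \eqref{control}. In that case $\|W_n^{\ne}\|\ge\frac12\eps_n^{1/11}$.

\emph{Claim.} There are compact intervals $\mathcal I_N\supset\dots\supset\mathcal I_{n_0}$ and continuous surjections $A_n:\mathcal I_n\to[\eps_n^{1/8},\eps_n^{1/10}]$ such that, for $a\in\mathcal I_n$ and $t\le t^\sharp(a)$,
\begin{equation}\label{claim}
\|W_n^{\ne}(t)\|\la A_n(a),\qquad\text{and}\qquad[W_n(t)]\ga A_n(a)\ \text{ if }t\ge3\tau_n.
\end{equation}
In particular, for $a\in\mathcal I_n$ no packet of index $j\ge n$ saturates.

For $n=N$ take $A_N(a)=a$ and use Proposition \ref{P1}(d). In the next two steps we pass from $n+1$ to $n$.

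\step1{The signal received by the $n$-th packet} Let $a\in\mathcal I_{n+1}$ and $t_1=\min\{t^\sharp,3\tau_n\}$. Let $q,\mathsf q$ be given by Proposition \ref{P2} for the $(n+1)$-th packet, and let $R,\sigma_*$ be as in Proposition \ref{P3} for the $n$-th. Put
\[
\sigma=r_n^{-5}q,\qquad\delta(t)=\sup_{[0,t]}\Bigl(\max_j|h_j-\bar h_j|_j+\|h_b-\bar h_b\|_{C^1}\Bigr).
\]
By \eqref{claim} for $n+1$, $\sigma$ has the size required in Proposition \ref{P3}(b), with $A=A_{n+1}(a)$. We now verify \eqref{signal}.

By \eqref{kernel}, $\delta(0)\le\eps_N^7\le\eps_n^2$. As long as $t\le t_1$ and $\delta\le\eps_n$, we estimate the contribution of each piece of $\omega-\bar\omega$ to $\delta$ and to $\nabla(h_n-\bar h_n)(x_n)$, using \eqref{kernel} for the packets.
\begin{itemize}
\item The background contributes at most $C\tau_n\delta$, by \eqref{bdiff}.
\item A packet $j<n$ contributes at most $\eps_j^3\delta$, by Proposition \ref{P3}(a), since $t\le3\tau_{j+1}$. Moreover $\|W_j^{\ne}-\bar W_j^{\ne}\|\le\delta$, so it does not saturate.
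\item The packet $n$ contributes at most $\eps_n^3(\delta+R)$, by Proposition \ref{P3}(a).
\item The packets $j\ge n+2$ together contribute at most $\sigma_*$, by \eqref{small}.
\item The packet $n+1$ contributes the term containing $\mathsf q$ in Proposition \ref{P2}, which is $O(\sigma)$, and an error at most $C(\tau_n\sigma+\sigma_*+\eps_{n+1}^7\delta)$.
\end{itemize}
The coefficients of $\delta$ have a sum which tends to $0$ as $n_0\to\infty$. Hence
\[
\delta\le C(\sigma+\sigma_*+\eps_n^3R)\le\eps_n^2.
\]
By continuity this holds on all of $[0,t_1]$, and the first part of \eqref{signal} follows.

The term containing $\mathsf q$ in $\nabla(h_n-\bar h_n)(x_n)$ is
\[
-\frac1{4\pi}\nabla^2\Bigl(\mathsf q:\nabla^2\frac1{|x|}\Bigr)\Big|_{x=\frac34r_ne_3}+O(q),
\]
where $O(q)=O(r_n^5\sigma)$ comes from the smooth part of the periodic kernel. On the $x_3$-axis, for indices in $\{1,2\}$,
\[
\partial_{ijkl}|x|^{-1}=3|x|^{-5}(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).
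\]
So, by Lemma \ref{positive}, the scalar product of this term with any $-\Pi_{(j,1)}$ is at least $\sigma/C$. All other contributions are at most $o(1)\sigma+C(\sigma_*+R)$ as $n_0\to\infty$. This proves \eqref{signal}.

\step2{Choice of the interval} For $a\in\mathcal I_{n+1}$ define
\[
A_n(a)=\min\Bigl\{2\eps_n^{1/10},\ \sup_{[0,t_1]}\|W_n^{\ne}\|\Bigr\}.
\]
On $[0,t_1]$ only the $n$-th packet can saturate. If the supremum is at most $2\eps_n^{1/10}$, none does, and $t^\sharp>3\tau_n$. Otherwise $\|W_n^{\ne}\|$ exceeds $2\eps_n^{1/10}$ before any saturation. In both cases, continuous dependence on the data shows that $A_n$ is continuous at $a$.

We apply Proposition \ref{P3}(b). Where $A_{n+1}=\eps_{n+1}^{1/8}$, it gives
\[
A_n\le\eps_{n+1}^{1/36-o(1)}<\eps_n^{1/8}.
\]
Where $A_{n+1}=\eps_{n+1}^{1/10}$ we must have $A_n=2\eps_n^{1/10}$. Indeed, otherwise $t_1=3\tau_n$ and $R(t_1)\ge\eps_{n+1}^{-1/45+o(1)}>1$, which contradicts \eqref{control}. So $A_n$ maps some compact interval $\mathcal I_n\subset\mathcal I_{n+1}$ exactly onto $[\eps_n^{1/8},\eps_n^{1/10}]$.

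For $a\in\mathcal I_n$ we have $t_1=3\tau_n$ and $|R(t_1)-A_n|\le\eps_{n+1}^{20}$. Proposition \ref{P3}(b) gives $[W_n(3\tau_n)]\ga A_n$, and Proposition \ref{P1}(b) gives \eqref{claim}. By the last sentence of Proposition \ref{P3}, the implicit factors do not accumulate along the induction. The Claim is proved. In particular $t^\sharp=T$ on $\mathcal I_{n_0}$.

\step3{Convergence to solutions} Let $A\in[\eps_{n_0}^{1/8},\eps_{n_0}^{1/10}]$. For every $N$ we have found a solution $\omega^{N,A}$ of \eqref{frame} on $[0,T]$, all of whose packets are controlled, with
\begin{equation}\label{label}
\sup_{[0,3\tau_{n_0}]}\|W_{n_0}^{\ne}\|=A.
\end{equation}
By Proposition \ref{P1}(a), each packet satisfies
\[
\|\BS_{\rm per}\omega_n\|_\infty\le CM_n\eps_n^4,\qquad\|\nabla\BS_{\rm per}\omega_n\|_\infty\le CM_n.
\]
Recall that $M_n\le|\log\eps_n|^{1+\nu}$. Separating the terms with $\eps_n^4\ge\varrho$ from the others, we get
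\[
\sum_nM_n\min\{\eps_n^4,\varrho\}\le C\varrho|\log\varrho|^{1+\nu},\qquad0<\varrho\le\tfrac12.
\]
Hence the velocities \eqref{unframe} satisfy \eqref{modulus} uniformly in $N$ and $A$. Their initial values are within $C\sum_{n\ge n_0}M_n\eps_n^{4(1-\theta)}<\eta/2$ of $V'$ in $C^\theta$, if $n_0$ is large.

Each piece $\omega_b,\omega_n$ is Lipschitz in $(x,t)$ uniformly in $N$, and the tails of the velocity series are uniformly small. We first fix a subsequence along which all the pieces of the reference solutions $\bar\omega^N$ converge uniformly. Their initial velocities converge to a field $v_0$ with $\|v_0-V\|_{C^\theta}<\eta$. Its vorticity is locally Lipschitz outside the origin, so $v_0$ is $C^1$ there. By Proposition \ref{P1}(c), $\bar W^N_{n_0}(0)$ converges to some $W_*\in X$.

For each $A$ we take a further subsequence along which all the pieces of $\omega^{N,A}$ converge. The velocities converge uniformly to a field $v^A$, and by interpolation also in $C([0,T];C^{1/2})$. By Schauder estimates the pressures with zero mean converge uniformly. So $v^A$ solves the Euler equations and satisfies \eqref{modulus}. It conserves the energy, because the approximations do. The data $\omega^{N,A}(0)$ and $\bar\omega^N(0)$ differ only in the $N$-th packet, whose velocity tends to zero. Hence $v^A(0)=v_0$ for every $A$.

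\step4{The solutions are distinct} We show that $v^A$ determines $A$. In the limit $\|\omega_n(t)\|_\infty\ge M_n/2$ for all $n$. Thus $\mathsf x(t)$ is the only point near which $\curl v^A(t)$ is unbounded. So $v^A$ determines $\mathsf x$, hence the limit vorticity in the moving frame, and hence the limit $h_{n_0}$ of the fields \eqref{hn}. By continuous dependence in \eqref{ode}, the profiles $W_{n_0}$ converge in $C([0,T];X)$ to the unique profile in $h_{n_0}$ with initial value $W_*$. Since $W_*$ does not depend on $A$, this profile is determined by $v^A$, and \eqref{label} recovers $A$ from it. Therefore $A\mapsto v^A$ is injective on $[\eps_{n_0}^{1/8},\eps_{n_0}^{1/10}]$.\qed

\end{document}
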